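\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\calA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\title{Asymptotically optimal universal graphs for trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a graph with $n$ vertices and $n\ln n+O(n\log\log n)$ edges that
has every forest on $n$ vertices as a subgraph. Any graph containing all these
forests has at least $n\ln n-O(n)$ edges, however many vertices it has. The best
previous construction, by Becker, Panagiotou and Pasch [2026], has about
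$2.88\,n\ln n$ edges.

This determines the asymptotic size of the sparsest universal graph for trees, a
problem that goes back to Chung and Graham [JCTB'78]. It also shows that extra
vertices give no asymptotic saving, and that forests of stars are asymptotically
as hard to contain as all trees.
\end{abstract}

\section{Introduction}

A graph is \emph{universal} for a family of graphs if every member of the family
is isomorphic to one of its subgraphs. Let $\calA_n$ be the family of forests on
$n$ vertices. We write $f_e(\calA_n)$ for the least number of edges in a
universal graph for $\calA_n$. We write $f_e^*(\calA_n)$ for the same minimum
over graphs with exactly $n$ vertices, so $f_e(\calA_n)\le f_e^*(\calA_n)$. Every
forest extends to a tree on the same vertices, so it makes no difference whether
one speaks of trees or forests.

A simple construction shows where a logarithm comes from. Every forest has a
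vertex whose removal leaves components of at most half the size. Map this vertex
to a host vertex that is adjacent to everything, and recurse on the components.
There are logarithmically many levels, and one hopes to pay $O(n)$ edges for
each. Since the sizes of the components are not known in advance, the host must
leave room for all possibilities. In the known constructions this costs a
constant factor on every level.

Chung and Graham~\cite{CG78,CG83} studied these quantities and found their order
of magnitude to be $n\log n$. A gap in their proof of the upper bound was later
noticed, and complete proofs are given in~\cite{FHT23,KKKW}. The leading constant
has remained open. The best lower bound is $n\ln n-O(n)$~\cite{GLST,KKKW}. The
best upper bound is $\frac{19}{6\ln 3}n\ln n+O(n)$, due to Becker, Panagiotou and
Pasch~\cite{BPP}, who split trees into three parts instead of two. See
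Table~\ref{tab:results}.

\begin{table}[htbp]
\centering
\begin{tabular}{l|l|c}
\toprule
\bf Bound & \bf Number of edges & \bf Reference\\
\midrule
Lower & $n\ln n-O(n)$ & \cite{GLST,KKKW}\\
Upper & $O(n\log n)$ & \cite{CG83,FHT23,KKKW}\\
Upper & $\frac{19}{6\ln 3}\,n\ln n+O(n)\approx 2.88\,n\ln n$ & \cite{BPP}\\
\midrule
Upper & $n\ln n+O(n\log\log n)$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Universal graphs for forests on $n$ vertices.}
\label{tab:results}
\end{table}

We prove that the lower bound is asymptotically correct.

\begin{theorem}\label{thm:main}
For every $n\ge 3$ there is a graph with exactly $n$ vertices and at most
$n\ln n+O(n\log\log n)$ edges that contains every forest on $n$ vertices as a
subgraph.
\end{theorem}

\begin{corollary}\label{cor:main}
Both $f_e(\calA_n)$ and $f_e^*(\calA_n)$ equal $(1+o(1))\,n\ln n$.
\end{corollary}

The lower bound uses only forests of stars, and we recall its short proof in
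Section~\ref{sec:stars}. The proof of Theorem~\ref{thm:main} is self-contained.

\subsection{Induced-universal graphs and adjacency labeling}
There are two classical ways to measure the cost of containing all forests. One
is the number of edges in a universal graph. The other is the number of vertices
in an \emph{induced}-universal graph, which corresponds to the length of
adjacency labels~\cite{KNR92}. Chung~\cite{Chung90} derived an $O(n\log n)$ bound
for the second measure from the first. Alstrup, Dahlgaard and Knudsen~\cite{ADK}
then showed that $O(n)$ vertices suffice, so that the optimal label length is
$\log_2 n+\Theta(1)$. Their paper is the starting point for this one, which
concerns the first measure.

\subsection{Universal graphs for other families}
Forests of bounded degree have universal graphs with $n$ vertices and $O(n)$
edges~\cite{BCLR89}. The logarithm in Theorem~\ref{thm:main} is therefore caused
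by vertices of high degree. For graphs of bounded treewidth see~\cite{KKKW,BPP}.
For planar graphs and other minor-closed families see~\cite{BCEGS82,EJM,DGJMMW}.

\subsection{Techniques}
We keep the usual binary hierarchy of separators~\cite{BCEGS82,CG83,BCLR89}, but
use it differently. On each level we remove polylogarithmically many vertices,
namely those that carry the most weight in small pendant subtrees. These subtrees
are then spread evenly over everything below. A removed vertex is made adjacent
to only a small fraction of the host vertices below it. The choice of the
heaviest vertices ensures that, seen from the bottom of the hierarchy, the
weights form a non-increasing sequence. One fixed family of neighborhoods can
serve all such sequences without waste.

That family is the nested system of partitions behind reservoir
sampling~\cite{Chao82,Vitter85} and the cut-and-paste rule for data
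placement~\cite{BSS00}. Splitting a forest evenly with respect to two weights is
as in~\cite{BCLR89}. Giving important vertices positions with many trailing zeros
is an idea used in~\cite{ADK}.

\subsection{What is left open}
The order of magnitude of $f_e(\calA_n)$ was already known, and what is new here
is its exact first-order term. We do not determine the second-order term: our
error is $O(n\log\log n)$, while that of the lower bound is $O(n)$. The result
does not shorten adjacency labels, and it does not give the leading constant for
treewidth two or for planar graphs.

\section{Preliminaries}

We use $\log$ for $\log_2$. For a positive integer $x$, let $\nu(x)$ be the
number of trailing zeros in its binary representation. Intervals of real numbers
are half-open, and $|C|$ is the total length of a finite union $C$ of such
intervals.

\paragraph{Trees}
For a vertex $v$ of a rooted tree $T$, the subtree $T_v$ consists of $v$ and all
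its descendants. The subgraph induced by a vertex set $W$ is $T[W]$. The
\emph{size} of a tree or forest is its number of vertices.

\paragraph{Orders with small cuts}
The next lemma is a standard use of the heavy-light decomposition~\cite{ST83}.

\begin{lemma}\label{lem:order}
Let $F$ be a forest of size at most $n$, with its components listed in any order.
The vertices of $F$ can be ordered, component by component, so that in every
prefix at most $\log n+1$ vertices have a neighbor outside the prefix.
\end{lemma}
\begin{proof}
Root each component and list it in preorder, always visiting a child with a
largest subtree last. Let $x$ be the last vertex of a prefix. A vertex of the
prefix with a neighbor outside it has an unvisited child. It is therefore either
$x$, or a proper ancestor of $x$ whose child towards $x$ is not its last child.
On the way up from $x$, the size of the subtree at least doubles at every such
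ancestor. Hence there are at most $\log n$ of them.
\end{proof}

\paragraph{Splitting with two weights}
We also need to split a forest in which some vertices are marked.

\begin{lemma}\label{lem:split}
Let $F$ be a forest of size $z\ge256$ with $r$ marked vertices. After deleting at
most $30$ vertices, the rest can be divided into two parts with no edges between
them, each of size between $z/3$ and $9z/16$ and with at most $9r/16$ marked
vertices.
\end{lemma}
\begin{proof}
Root the components, and consider non-negative vertex weights of total $\omega$.
While some vertex has a subtree of weight more than $\omega/16$ in the current
forest, delete a deepest such vertex. The subtrees of its children become
components of weight at most $\omega/16$ and are not touched again. Each step
disposes of more than $\omega/16$ weight, so there are at most $15$ steps.

Do this once for size and once for marks. The remaining components have sizes
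$z_i\le z/16$ and contain $r_i\le r/16$ marks. The polytope
\[
 \Bigl\{x:\ 0\le x_i\le1,\quad \sum x_iz_i=\tfrac12\sum z_i,\quad
 \sum x_ir_i=\tfrac12\sum r_i\Bigr\}
\]
is non-empty, and an extreme point of it has at most two fractional coordinates.
Round these to a nearest integer, and put component $i$ in the first part if
$x_i=1$. Rounding changes the two sums by at most $z/16$ and $r/16$. This gives
the upper bounds. Each part has size at least $(z-30)/2-z/16\ge z/3$.
\end{proof}

\section{A warmup: forests of stars}\label{sec:stars}

Forests of stars show where $n\ln n$ comes from. We first recall the lower bound.

\begin{lemma}[\cite{GLST,KKKW}]\label{lem:lower}
$f_e(\calA_n)\ge n\ln n-2n$.
\end{lemma}
\begin{proof}
Take a universal graph and delete a vertex of maximum degree $n$ times. For every
$j\le n$ the original graph contains $j$ disjoint stars of size $\floor{n/j}$.
One of them survives the first $j-1$ deletions, so the $j$th deletion removes at
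least $\floor{n/j}-1$ edges. The sum of these numbers is at least $n\ln n-2n$.
\end{proof}

To match this bound, the $j$th host vertex may be adjacent to only about a $1/j$
fraction of the graph. Consider a continuous version of the problem, in which the
leaves of the stars must fill $[0,1)$. We want fixed sets $C_j$ of length $1/j$
such that, for every forest of stars, the leaves of the $j$th largest star can be
put inside $C_j$. Such sets are given by the case $w_1=\dots=w_N=1$ of the next
lemma. General weights will be needed for general trees.

\begin{lemma}\label{lem:share}
Let $w_1=1$, let $w_2,\dots,w_N>0$, and put $W_j=w_1+\dots+w_j$. There are sets
$C_1,\dots,C_N\subseteq[0,1)$, each a union of at most $N^2$ intervals, with the
following properties.
\begin{enumerate}[label=(\alph*)]
\item $\sum_i|C_i|\le1+\ln W_N$.
\item Let $\delta_1\ge\dots\ge\delta_N\ge0$ and $S=\sum_iw_i\delta_i>0$. Then
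$[0,1)$ can be partitioned into at most $N^3$ intervals, each with an
\emph{owner} in $\{1,\dots,N\}$, so that the intervals owned by $i$ lie in $C_i$
and have total length $w_i\delta_i/S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $j$ we define a partition $C_{1,j},\dots,C_{j,j}$ of $[0,1)$ with
$|C_{i,j}|=w_i/W_j$. Start with $C_{1,1}=[0,1)$. For $i<j$ let $C_{i,j}$ be the
leftmost part of $C_{i,j-1}$ of total length $w_i/W_j$. Let $C_{j,j}$ be what
remains of $[0,1)$. Its length is $1-W_{j-1}/W_j=w_j/W_j$.

Set $C_i=C_{i,i}$, so that $C_{i,j}\subseteq C_i$ for all $j\ge i$. For $i\ge2$ we
have $|C_i|=1-W_{i-1}/W_i\le\ln(W_i/W_{i-1})$, which gives (a).

Step $j$ creates at most $j-1$ new endpoints. The endpoints from all steps thus
cut $[0,1)$ into at most $N^2$ \emph{elementary} intervals, and every $C_{i,j}$ is
a union of these.

For (b), put $\delta_{N+1}=0$ and $\alpha_j=W_j(\delta_j-\delta_{j+1})/S$. These
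numbers are non-negative, and summation by parts shows that they add up to $1$.
Cut every elementary interval into $N$ parts in the proportions
$\alpha_1,\dots,\alpha_N$. The owner of the $j$th part is the index $i$ for which
the elementary interval lies in $C_{i,j}$. The parts owned by $i$ lie in $C_i$,
and their total length is
\[
 \sum_{j\ge i}\alpha_j\frac{w_i}{W_j}
 =\frac{w_i}{S}\sum_{j\ge i}(\delta_j-\delta_{j+1})
 =\frac{w_i\delta_i}{S}.\qedhere
\]
\end{proof}

\section{An optimal graph for general trees}\label{sec:general}

We now construct the graph of Theorem~\ref{thm:main} and prove that it is
universal. Its edges are counted in Section~\ref{sec:count}. We may assume that
$n$ is sufficiently large, since the complete graph will do for bounded $n$.

A general tree differs from a forest of stars in two respects. Its vertices of
high degree are connected to one another, so they cannot simply be sorted by
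degree. Also, they carry whole subtrees and not just leaves. We deal with the
first difference by sorting along the branches of a separator hierarchy. For the
second we use a local graph that can afford to lose a constant factor, because it
is used only on sets of polylogarithmic size.

\subsection{The local graph}

Let $L$ be the graph on the positive integers in which distinct $x$ and $y$ are
adjacent if
\[
 |x-y|\le 2^{\,9+\max(\nu(x),\nu(y))}.
\]
The following lemma is proved in Section~\ref{sec:local}.

\begin{lemma}\label{lem:local}
For $z\ge2$, the graph $L[\{1,\dots,z\}]$ has $O(z\log z)$ edges. If $I$ is a set
of $c$ consecutive positive integers, then every forest of size $c$ can be
embedded in $L[I]$. If the forest has at most $r$ marked vertices and
$c\ge256\cdot2^ar^2$ for an integer $a\ge1$, then the embedding can be chosen to
map all marked vertices to multiples of $2^a$.
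\end{lemma}

\subsection{The host graph}

\paragraph{Parameters}
Put $\lambda=\ceil{\log n}$ and
\[
 P=\lambda^3,\qquad s=\lambda+1,\qquad q=P+s,
\]
\[
 k=\lambda^{42},\qquad \Delta=\lambda^{59},\qquad
 \Lambda=\lambda^{71},\qquad m=\lambda^{75}.
\]
Here $k$ bounds the size of a small subtree, $\Delta$ is a tolerance for rounding
errors, $\Lambda$ is a period, and $m$ is roughly the size at which the hierarchy
stops. The exponents have not been optimized. Let $d=\floor{\log(n/2m)}$, and let
$a$ be the integer with $\lambda^4\le2^a<2\lambda^4$.

\paragraph{Regions, slots and blocks}
The $n$ vertices of the host are arranged in a complete binary tree of
\emph{regions}, of depth $d$. The region at depth $0$ is the whole vertex set. A
region of size $z$ at depth $t<d$ consists of
\begin{itemize}
\item $q$ vertices called its \emph{slots}, of which $P$ are \emph{regular} and
$s$ are \emph{spare}, and
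\item two child regions, of sizes $\ceil{(z-q)/2}$ and $\floor{(z-q)/2}$.
\end{itemize}
The slots \emph{above} a region are the slots of its proper ancestors.

The regions at depth $d$ are called \emph{blocks}. By induction, a region at depth
$t$ has size between $n/2^t-(q+1)$ and $n/2^t$. Hence every block has size $z$
with $m\le z\le4m$. We number its vertices $1,\dots,z$ and call them
\emph{positions}. The number of slots above a block is $R=qd\le2\lambda^4$.

\paragraph{Indices and weights}
The regular slots of a region at depth $t$ get the indices $tP+1,\dots,(t+1)P$.
For each of these indices $i$ we set $w_i=2^t$. Let $N=Pd\le\lambda^4$. Above
every block there is exactly one regular slot of each index $1,\dots,N$, and
$W_N<P2^d\le n$.

Let $C_1,\dots,C_N$ be the sets given by Lemma~\ref{lem:share} for these weights.
Scale them and repeat them with period $\Lambda$:
\[
 \widehat C_i=\{\Lambda(j+y): j\in\mathbb Z,\ y\in C_i\}.
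\]

\paragraph{Edges}
The host has five kinds of edges. The last four are added for every block.
\begin{enumerate}[label=(E\arabic*)]
\item Two slots are adjacent if they belong to the same region, or if one is above
the region of the other.
\item The positions of the block are joined as in $L$.
\item Every slot above the block is adjacent to the first $\Lambda$ positions, to
the last $2\Lambda$ positions, and to all positions divisible by $2^a$.
\item Every spare slot above the block is adjacent to the last $20m/\lambda^2$
positions.
\item The regular slot of index $i$ above the block is adjacent to all positions
within distance $\Delta$ of $\widehat C_i$.
\end{enumerate}
Only (E5) contributes to the leading term.

\subsection{Assigning vertices to regions}

Let $T$ be a rooted tree of size $n$. We assign to each region $X$ a set
$V_X\subseteq V(T)$ with $|V_X|=|X|$, starting with $V(T)$ at depth $0$. Along the
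way we fill the slots, and we maintain the following invariant.
\begin{quote}
(I) Every neighbor of $V_X$ outside $V_X$ occupies a slot above $X$.
\end{quote}

\begin{definition}
A \emph{twig} of a vertex $u$ is a subtree $T_v$ of size at most $k$, where $v$ is
a child of $u$. For any vertex $u$ of $T$, the \emph{demand} $D_X(u)$ is the total
size of the twigs of $u$ that are entirely contained in $V_X$.
\end{definition}

Let $X$ be a region that is not a block, with children $X_1,X_2$ of sizes
$z_1\ge z_2$. We process it in three steps.

\begin{enumerate}
\item Choose $P$ vertices of $V_X$ with the largest demands $D_X$, breaking ties
arbitrarily. Put them in the regular slots of $X$, with demands non-increasing as
the index increases. Let $W$ be the rest of $V_X$, so $|W|=z_1+z_2+s$.

\item Call a vertex \emph{active} at $X$ if it occupies a regular slot of $X$ or
any slot above $X$. Let $D'(u)$ be the total size of the twigs of an active vertex
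$u$ that are contained in $W$. Each of these twigs is a component of $T[W]$.
Greedily choose two disjoint families of them, called \emph{left} and
\emph{right}, each of total size between $D'(u)/2-k$ and $D'(u)/2$. Do this for
every active vertex.

\item Order $T[W]$ by Lemma~\ref{lem:order}, with all left twigs first and all
right twigs last. Let $A$ be the prefix of size $z_1+s$. Choose a set
$Y\subseteq A$ of exactly $s$ vertices that includes all vertices of $A$ with a
neighbor in $W\setminus A$. Put $Y$ in the spare slots of $X$, and set
$V_{X_1}=A\setminus Y$ and $V_{X_2}=W\setminus A$.
\end{enumerate}

There are no edges between $V_{X_1}$ and $V_{X_2}$, so (I) is preserved. We next
check that each step nearly halves the demands of the active vertices.

\begin{lemma}\label{lem:halve}
If $u$ is active at $X$, then $|D_{X_j}(u)-D_X(u)/2|\le qk$ for $j=1,2$.
\end{lemma}
\begin{proof}
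The twigs of $u$ are disjoint, so removing one vertex destroys at most one of
them. Hence $D_X(u)-Pk\le D'(u)\le D_X(u)$.

The left twigs of all active vertices form a prefix of size at most
$|W|/2\le|A|$. They all lie in $A$, and at most $s$ of them meet $Y$. The right
twigs form a suffix of size at most $|W|/2$. Since $z_2\ge|W|/2-s$, at most $s$ of
them meet $A$. Therefore
\[
 D_{X_j}(u)\ge D'(u)/2-(s+1)k\qquad(j=1,2).
\]
Also $D_{X_1}(u)+D_{X_2}(u)\le D'(u)$. So each $D_{X_j}(u)$ is within $(s+1)k$ of
$D'(u)/2$, and hence within $(s+1+P/2)k\le qk$ of $D_X(u)/2$.
\end{proof}

Put $\eps=2qk\le4\lambda^{45}$. A vertex that is active at $X$ remains active at
all descendants of $X$. In repeated applications of Lemma~\ref{lem:halve} the
earlier errors are halved each time. So, if $u$ is active at a region $X$ of depth
$t$ and $B$ is a block in $X$, then
\begin{equation}\label{eq:spread}
 |D_B(u)-2^{t-d}D_X(u)|\le\eps .
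\end{equation}

Now fix a block $B$. Let $u_i$ be the vertex in the regular slot of index $i$
above $B$. Let $\delta_i=D_X(u_i)$, where $X$ is the region of that slot, and put
\[
 g_i=2^{-d}w_i\delta_i,\qquad G=\sum_{i=1}^Ng_i .
\]

\begin{lemma}\label{lem:demands}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\delta_1\ge\delta_2\ge\dots\ge\delta_N$.
\item $|D_B(u_i)-g_i|\le\eps$ for every $i$, and $G\le5m$.
\item The demands $D_B(u)$ of the vertices $u$ in spare slots above $B$ add up to
at most $15m/\lambda^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Within one region, (a) holds by Step~1. A vertex chosen in a child $X'$ of $X$ was
available at $X$ but was not chosen there. Its demand satisfies
$D_{X'}(u)\le D_X(u)$, so it is at most the demand of every vertex in a regular
slot of $X$. This proves (a).

The first part of (b) is \eqref{eq:spread}. The twigs counted by the numbers
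$D_B(u_i)$ are distinct components of $T[V_B]$. Hence $G\le4m+N\eps\le5m$.

For (c), let $u$ occupy a spare slot of the ancestor $X$ of $B$ at depth $t$. Let
$X'$ be the child of $X$ containing $B$. Then $D_{X'}(u)\le D_X(u)\le\delta_i$ for
each of the $P$ indices $i$ of depth $t$. Either $X'=B$, or $u$ is active at $X'$
and \eqref{eq:spread} applies. In both cases
\[
 D_B(u)\le2^{t+1-d}D_{X'}(u)+\eps
 \le\frac2P\sum_{i=tP+1}^{(t+1)P}g_i+\eps .
\]
Summing over the $s$ spare slots at each depth gives at most
$2sG/P+sd\eps\le15m/\lambda^2$.
\end{proof}

\subsection{Embedding a block}

It remains to map $V_B$ onto the positions $1,\dots,z$ of $B$. We sort the
components of $T[V_B]$ into three kinds. A component is a \emph{regular twig} or a
\emph{spare twig} if it is a twig of a vertex in a regular or a spare slot above
$B$, respectively. The other components together form the \emph{core}.

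From left to right, the block will hold the core, most of the regular twigs, the
spare twigs, and finally the leftover regular twigs. Each twig receives a set of
consecutive positions and is embedded there by Lemma~\ref{lem:local}. Its only
edge to the rest of $T$ joins its root to its parent. So it suffices to make sure
that all its positions are adjacent to the slot of that parent.

\paragraph{The core}
Let $c$ be the size of the core. Mark each core vertex that has a neighbor outside
$V_B$. By (I), such a neighbor occupies a slot above $B$.

A marked vertex is either the parent of a vertex in such a slot, or the top vertex
of its component with its own parent in such a slot. There are at most $R$
vertices of the first type, and they lie in at most $R$ components. Every other
component is a full subtree $T_v$. If $v$ is marked, this subtree has size more
than $k$, because it is not a twig. The number of marks is thus at most
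\[
 2R+4m/k\le5\lambda^{33}.
\]

Embed the core in positions $1,\dots,c$ by Lemma~\ref{lem:local}. If
$c\le\Lambda$, then by (E3) all these positions are adjacent to all slots above
$B$. Otherwise
\[
 c>\lambda^{71}\ge256\cdot2^a\cdot(5\lambda^{33})^2,
\]
so we can map all marks to multiples of $2^a$. These too are adjacent to all slots
above $B$ by (E3).

\paragraph{The regular twigs}
Let $\ell=\floor{G/\Lambda}\le5\lambda^4$. If $\ell=0$, we declare all regular
twigs to be leftovers. Suppose that $\ell\ge1$.

By Lemma~\ref{lem:demands}(a) we may apply Lemma~\ref{lem:share}(b) to
$\delta_1,\dots,\delta_N$. Scale the resulting partition by $\Lambda$, repeat it
periodically, and restrict it to the real interval $[c,c+\ell\Lambda)$. We obtain
at most $\ell N^3+1\le6\lambda^{16}$ intervals. Those owned by $i$ lie in
$\widehat C_i$. Since $[c,c+\ell\Lambda)$ has the length of $\ell$ full periods,
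their total length is
\[
 \ell\Lambda\,g_i/G\le g_i .
\]

Go through the intervals from left to right. To an interval $J$ with owner $i$,
allot an inclusion-maximal family of not yet allotted twigs of $u_i$ in $V_B$
whose total size is at most $|J|$. The \emph{deficit} of $J$ is $|J|$ minus this
total size.

If some twig of $u_i$ in $V_B$ is never allotted, then by maximality every
interval owned by $i$ has deficit less than $k$. Otherwise the deficits of these
intervals add up to at most $g_i-D_B(u_i)\le\eps$. The sum of all deficits is
therefore at most
\begin{equation}\label{eq:deficit}
 6\lambda^{16}k+N\eps<\Delta .
\end{equation}

Lay out the allotted twigs consecutively from position $c+1$, in the order of
their intervals. Consider an interval $J=[\alpha,\beta)$ with owner $i$, and let
$\sigma$ be the sum of the earlier deficits. The twigs allotted to $J$ start at
position $\alpha-\sigma+1$ and end no later than $\beta$. By \eqref{eq:deficit},
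all their positions are within distance $\Delta$ of $J\subseteq\widehat C_i$. They
are thus adjacent to the slot of $u_i$ by (E5).

\paragraph{The spare twigs and the leftovers}
The leftovers are the regular twigs that were not allotted. By
Lemma~\ref{lem:demands}(b) and \eqref{eq:deficit}, their total size is at most
\[
 (G+N\eps)-(\ell\Lambda-\Delta)\le2\Lambda .
\]
This bound also holds when $\ell=0$.

Lay out the spare twigs next, and then the leftovers. As $|V_B|=z$, this fills the
block exactly. The leftovers lie in the last $2\Lambda$ positions, so (E3) joins
them to their parents. By Lemma~\ref{lem:demands}(c), the spare twigs lie in the
last $15m/\lambda^2+2\Lambda\le20m/\lambda^2$ positions, so (E4) joins them to
their parents.

\paragraph{Correctness}
We have defined a bijection from $V(T)$ to the vertices of the host. Consider an
edge of $T$. If it has an end in some $V_B$, then by (I) its other end is in $V_B$
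or in a slot above $B$. Both cases were handled above. Otherwise both ends occupy
slots. By (I), these slots belong to the same region, or one is above the region
of the other. They are then adjacent by (E1). Hence the host contains $T$.

\section{Proof of the local lemma}\label{sec:local}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Charge each edge to an end with the larger value of $\nu$. A position $x$ is
charged at most $2^{10+\nu(x)}$ edges. For each $v\le\log z$ there are at most
$z/2^v$ positions $x\le z$ with $\nu(x)=v$. This gives $O(z\log z)$ edges.

We embed the forest recursively. A call receives a forest $F$ and a set $Z$ of
$|V(F)|$ positions. The set $Z$ will be an interval of integers with the positions
used by ancestor calls removed, and those positions will all be even. Consecutive
elements of $Z$ therefore differ by at most $2$, so
\begin{equation}\label{eq:span}
 \max Z-\min Z<2|Z|.
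\end{equation}
The first call has $Z=I$.

If $|Z|<256$, then $Z$ is a clique of $L$ by \eqref{eq:span}, and any bijection
will do.

Otherwise let $v=\floor{\log|Z|}-7\ge1$. The range from $\min Z$ to $\max Z$ has
at least $2^{v+7}$ integers, and so at least $64$ of them satisfy $\nu(x)=v$. Each
call will use at most $30$ positions, all with $\nu(x)$ equal to its own value of
$v$. Sizes will shrink by a factor of at least $16/9$ from parent to child. Since
$(16/9)^2>2$, only the parent call can have the same value of $v$ as the present
one. Hence $Z$ has at least $34$ positions with $\nu(x)=v$.

Apply Lemma~\ref{lem:split} to $F$, and map the deleted vertices to such
positions. These positions are even. By \eqref{eq:span} they are adjacent to all
other elements of $Z$, because $2|Z|<2^{v+9}$. Divide the rest of $Z$ into an
initial and a final segment with the sizes of the two parts, and recurse on both.
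This produces an embedding.

Finally, suppose that there are at most $r$ marks and that $c\ge256\cdot2^ar^2$. A
call at depth $j$ has size at least $c/3^j$ and at most $r(9/16)^j$ marks. If it
has any mark, then $(16/9)^j\le r$, and hence $3^j\le(16/9)^{2j}\le r^2$. Its size
is then at least $256\cdot2^a$. So it is not a base case, and its value of $v$
exceeds $a$. Every mark is therefore mapped to a multiple of $2^a$.
\end{proof}

\section{Number of edges}\label{sec:count}

There are $2^d\le n/m$ blocks and fewer than $q2^d$ slots. Charge each edge of
kind (E1) to an end in the deeper region. This gives at most $q2^dR=O(n)$ such
edges.

Now fix a block of size $z$, where $m\le z\le4m$. By Lemma~\ref{lem:local} it has
$O(m\log m)$ edges of kind (E2). The number of edges of kind (E3) is at most
\[
 R\,(3\Lambda+z/2^a)=O(m),
\]
and the number of kind (E4) is at most $sd\cdot20m/\lambda^2=O(m)$.

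For (E5), only the part of $\widehat C_i$ between $1-\Delta$ and $z+\Delta$
matters. This range meets at most $z/\Lambda+3=O(\lambda^4)$ periods. In these
periods, $\widehat C_i$ has total length at most $(z+3\Lambda)|C_i|$ and consists
of $O(\lambda^4N^2)=O(\lambda^{12})$ intervals. At most $y+2\Delta+1$ integers are
within distance $\Delta$ of an interval of length $y$. So the slot of index $i$
sends at most
\[
 (z+3\Lambda)|C_i|+O(\lambda^{12}\Delta)
\]
edges of kind (E5) to the block. We sum over the $N\le\lambda^4$ indices, using
Lemma~\ref{lem:share}(a) and $W_N\le n$. The result is at most
\[
 (z+3\Lambda)(1+\ln n)+O(\lambda^{16}\Delta)=z\ln n+O(m).
\]

The sizes of the blocks add up to at most $n$. The host therefore has at most
\[
 n\ln n+O(n\log m)=n\ln n+O(n\log\log n)
\]
edges. It has $n$ vertices, and by Section~\ref{sec:general} it contains every
tree, and hence every forest, on $n$ vertices. This proves
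Theorem~\ref{thm:main}. Corollary~\ref{cor:main} follows with
Lemma~\ref{lem:lower}.

\end{document}
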